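\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm,url}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\A{{\mathbb A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\bfg}{{\mathbf g}}

\begin{document}

\title{Asymptotic Diversity in Parametric Families of Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $t$ be a rational function of degree $\nu\ge2$ on a curve $X$ over $\Q$, and let $P_n$ be a point of $X$ above the integer $n$. Bilu and Luca showed that the list $\Q(P_1),\ldots,\Q(P_N)$ contains at least $N/(\log N)^{1-\eta}$ distinct fields. We prove that it contains $N-o(N)$ pairwise non-isomorphic fields, in most cases with a power saving in the error term. Two families are excluded: the curves $u^\nu=at+b$, for which the statement is false, and the curves $u^2=f(t)$ with $f$ of odd degree and without rational roots. For all $X$ and $t$, these families included, we obtain at least $N/30$ fields when $N$ is large. In particular, the conjecture of Cutter, Granville and Tucker on the fields $\Q(\sqrt{f(n)})$ holds for every $f$ of even degree.
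\end{abstract}

\section{Introduction}

\textit{The curve $X$ is always smooth, projective and geometrically irreducible. The auxiliary affine curves used in the proofs may be singular or reducible.}

\bigskip

Consider a curve $X$ of genus $\bfg$ over $\Q$ and a function $t\in\Q(X)$ of degree $\nu\ge2$. For each positive integer $n$ choose $P_n\in X(\bar\Q)$ with $t(P_n)=n$. By Hilbert's Irreducibility Theorem, $\Q(P_n)$ has degree $\nu$ for almost every $n$. We are interested in how often this field is new, and we set
$$
\DD(N)=\text{the number of isomorphism classes among $\Q(P_1),\ldots,\Q(P_N)$}.
$$
The number of distinct subfields of $\bar\Q$ in this list lies between $\DD(N)$ and $\min\{N,\nu\DD(N)\}$.

Dvornicich and Zannier~\cite{DZ94} obtained $\DD(N)\gg N/\log N$ by following the primes that ramify in these fields. Bilu and Luca~\cite{BL17} worked with square-free numbers in place of primes, and gained a power of the logarithm.

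\begin{theorem}[Bilu, Luca]
\label{tbl}
There is $\eta=\eta(\bfg,\nu)>0$ such that $\DD(N)\ge N/(\log N)^{1-\eta}$ for large~$N$.
\end{theorem}

Their \textit{Weak Diversity Conjecture} predicts that $\DD(N)\ge cN$ with some $c=c(X,t)>0$. It was known in the following cases:
\begin{itemize}
\item $t$ has a critical value of degree $2$ or $3$ over $\Q$, see~\cite{DZ94};
\item all the critical values are rational, and the monodromy group is either abelian~\cite{BL17b} or large in a suitable sense~\cite{DZ95};
\item $t$ has at least three distinct poles, by a theorem of Corvaja and Zannier~\cite{CZ03}.
\end{itemize}
Hasson and Obus~\cite{HO17} deduced the general case from the $abc$ conjecture, and singled out double covers as the apparently hardest case. For double covers there is an older and more precise prediction~\cite{CGT03}.

\begin{conjecture}[Cutter, Granville, Tucker]
\label{ccgt}
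If $f\in\Z[T]$ is separable and of degree at least $2$, then the number of distinct fields $\Q(\sqrt{f(n)})$ with $1\le n\le N$ is asymptotic to $N$.
\end{conjecture}

In~\cite{CGT03} this is proved in degree $2$, and in all degrees under the $abc$ conjecture. The natural approach goes through the square-free values of $f$. These are understood when the irreducible factors of $f$ have degree at most $3$, by the work of Hooley~\cite{Ho67}; quartics are treated in the recent preprint~\cite{OA26}. See also~\cite{BWX26} for products of polynomial values that are squares.

In this article we count the pairs of fibers that give the same field, and we need no theorem on square-free values of non-linear polynomials. Let $G$ be the \textit{geometric monodromy group} of $t$, that is, the Galois group of the normal closure of $\bar\Q(X)/\bar\Q(t)$. Note that $|G|\ge\nu$, and that $|G|=2$ exactly when $\nu=2$. Our principal result replaces the lower bound of Theorem~\ref{tbl} by an asymptotic formula.

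\begin{theorem}
\label{tmain}
Assume that $t$ has at least two finite critical values. If $\nu=2$ and $\infty$ is a critical value, assume in addition that some finite critical value is rational. Then
$$
\DD(N)\sim N\qquad(N\to\infty).
$$
More precisely, there is $\eta=\eta(\bfg,\nu)>0$ such that $N-\DD(N)$ is
\begin{enumerate}
\item[\textup{(a)}] $O\bigl(N^{1/2+1/\sqrt{|G|}-\eta}\bigr)$ if $|G|\ge4$;
\item[\textup{(b)}] $O(N^{1-\eta})$ if $|G|=3$ and $\infty$ is not a critical value;
\item[\textup{(c)}] $O(N/\log\log N)$ if $|G|=3$ and $\infty$ is a critical value;
\item[\textup{(d)}] $O(N^{1/2+\eps})$, for every $\eps>0$, if $|G|=2$ and $\infty$ is not a critical value.
\end{enumerate}
\end{theorem}

In particular, Conjecture~\ref{ccgt} holds whenever $f$ has even degree or a rational root. The exponent $1/2$ in~(d) cannot be lowered: on the curve $u^2=t(t+1)$ the fibers above $n$ and $4n(n+1)$ give the same field.

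The first hypothesis of the theorem is necessary. If $t$ has a single finite critical value $a/b$, with $b>0$, then $X$ has an equation $u^\nu=c(bt-a)$; see Section~\ref{sproofs}. Irreducible fibers above $n$ and $n'$ then give isomorphic fields whenever $bn'-a=(b+1)^\nu(bn-a)$, so that $N-\DD(N)\gg N$.

The second hypothesis should be superfluous, but we have not been able to remove it. Thus we do not prove the asymptotic formula for the curves $u^2=f(t)$ with $f$ of odd degree and without rational roots. We do show that a positive proportion of their fibers give new fields, and that this proportion is bounded below independently of the curve.

\begin{theorem}
\label{tall}
For every $X$ and every $t$ of degree at least $2$, we have $\DD(N)\ge N/30$ for all sufficiently large $N$.
\end{theorem}

So the Weak Diversity Conjecture holds, with an absolute constant.

\bigskip

Let us describe the method. If the fibers above $x$ and $y$ give the same field, then $(x,y)$ lifts to an integral point on a cover of the plane of degree at least $|G|$. This cover is closely related to the self-twisted cover of D\`ebes~\cite{De17}, who counts points on it with one variable fixed. We let both variables move, and apply the determinant method of Bombieri and Pila~\cite{BP89} and Heath-Brown~\cite{HB06}, in the global form due to Salberger~\cite{Sa23}. As in the work~\cite{BCSSV25} on thin sets, we combine it with the bound of Binyamini, Cluckers and Novikov~\cite{BCN24} for curves. This already gives a power saving when $|G|\ge5$.

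For smaller groups we use two more resources. The first is the expansion of the cover at infinity, as in Runge's method and in Heath-Brown's real-analytic determinant method~\cite{HB09}. The second is the observation underlying~\cite{DZ94} and~\cite{BL17}: the ramified primes divide the value of a fixed polynomial $F$. Hence $F(x)$ and $F(y)$ have a large common divisor. Such a divisor measures proximity to the finite set $F(x)=F(y)=0$ (compare~\cite{Si05}), and we make our auxiliary polynomials vanish on this set. If the order of vanishing is $\sigma$ times the degree, we gain a quantity of order $\sigma$ and lose one of order $\sigma^2$. This is what decides the cases $|G|=2$ and $|G|=4$, where the other estimates are exactly borderline.

\subsubsection*{Plan of the article}
Section~\ref{snota} fixes the notation and quotes the results we need on integral points. In Section~\ref{scoin} we turn repeated fields into integral points and count those lying on a given curve. The main determinant estimate is proved in Section~\ref{saux}. Sections~\ref{seven} and~\ref{sodd} deal with double covers, and Section~\ref{scubic} with pure cubic covers. Both theorems are deduced in Section~\ref{sproofs}.

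\section{Notation and Conventions}
\label{snota}

We use the following conventions:
\begin{itemize}
\item $p$ is a prime number and $N$ is a large integer;
\item $\eps$ is an arbitrarily small positive number, not necessarily the same at each occurrence;
\item implied constants, the terms $o(1)$ and the meaning of ``large'' may depend on $X$, $t$, $\eps$ and on the parameters declared to be fixed, and on nothing else;
\item an affine curve is called irreducible if it is irreducible over $\bar\Q$.
\end{itemize}

Write $\Q(X)=\Q(t,u)$ with $H(t,u)=0$, where $H\in\Z[T,U]$ is monic of degree $\nu$ in $U$. Let $\CC$ be the set of finite critical values of $t$, and let $F\in\Z[T]$ be a primitive separable polynomial whose set of roots is $\CC$. Put $d=\deg F$. The Riemann--Hurwitz formula gives $1\le d\le2\bfg-2+2\nu$.

There is $p_0\ge\nu$ such that every $p>p_0$ ramified in $\Q(P_n)$ divides $F(n)$; see \cite[Section~3, Property~A]{BL17} and~\cite{Bi18}. Let $m(n)$ be the product of the primes $p>p_0$ ramified in $\Q(P_n)$. Thus $m(n)$ is square-free and divides $F(n)$.

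For $a\ge0$ we put
$$
e_a(T)=T^{a-d\lfloor a/d\rfloor}F(T)^{\lfloor a/d\rfloor},
$$
a polynomial of degree exactly $a$. If an integer $m$ divides both $F(x)$ and $F(y)$, and $w\ge2d$, then
\begin{equation}
\label{ediv}
m^{\lceil w/d\rceil-2}\mid e_a(x)e_b(y)\qquad\text{whenever $a+b\ge w$}.
\end{equation}

\subsection{Coincidences}
Fix $n_0\ge1$ exceeding the absolute values of all the zeros of the $U$-discriminant of $H$; these zeros include $\CC$. Call an integer $n$ \textit{regular} if $n>n_0$ and $H(n,U)$ is irreducible over $\Q$. In this case $\Q(P_n)\cong\Q[U]/(H(n,U))$. All but $O(N^{1/2})$ of the positive integers $n\le N$ are regular \cite[Chapter~9]{Se97}.

A \textit{coincidence} is a pair $(x,y)$ of regular integers such that $y<x\le N$ and $\Q(P_x)\cong\Q(P_y)$. Its \textit{modulus} is the number $m(x)=m(y)$, which divides both $F(x)$ and $F(y)$. A field shared by $j$ regular integers produces at least $j-1$ coincidences. Hence, for every set $E\subset\{1,\ldots,N\}$,
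\begin{equation}
\label{ebasic}
N-\DD(N)\le|E|+\bigl|\{\text{coincidences $(x,y)$ with $x,y\notin E$}\}\bigr|+O(N^{1/2}).
\end{equation}

\subsection{Integral Points on Curves}
We quote two estimates. The first is \cite[Theorem~2]{BCN24}. The second is a special case of \cite[Theorem~15]{HB06}; see also the introduction of~\cite{BH05}.

\begin{theorem}[Binyamini, Cluckers, Novikov]
\label{tbcn}
An irreducible plane curve of degree $b$ has $O\bigl(b^2N^{1/b}(\log N)^{O(1)}\bigr)$ integral points in $[-N,N]^2$, with absolute implied constants.
\end{theorem}

\begin{theorem}[Heath-Brown]
\label{thb}
Let $\Psi\in\Z[T_1,T_2]$ be absolutely irreducible and of degree $b\ge1$ in $T_2$, and let $B_1,B_2\ge2$. Then $\Psi$ has $O\bigl(B_1^{1/b}(B_1B_2)^\eps\bigr)$ integral zeros with $|T_1|\le B_1$ and $|T_2|\le B_2$. The implied constant depends only on $\deg\Psi$ and $\eps$.
\end{theorem}

We use Theorem~\ref{thb} in the following form.

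\begin{lemma}
\label{lcurve}
Fix $C\ge1$. Let $\Gamma\subset\A^e$ be an irreducible curve with $e\le C$ and $\deg\Gamma\le C$. Let $h$ be a polynomial over $\Q$ of degree at most $C$ which defines on $\Gamma$ a function of degree $b\ge1$, and let $1\le B\le N^C$. Then there are $O(B^{1/b}N^\eps)$ integral points of $\Gamma$ in $[-N^C,N^C]^e$ at which $h$ takes a value in $\Z\cap[-B,B]$.
\end{lemma}

\begin{proof}
If $\Gamma$ is not defined over $\Q$, its rational points also lie on a conjugate curve, and there are $O(1)$ of them. Otherwise, since $b=O(1)$, there is a linear form $\ell$ with bounded integral coefficients such that $\bar\Q(\Gamma)=\bar\Q(h,\ell)$. The image of $\Gamma$ under $(h,\ell)$ has an equation over $\Z$ of bounded degree, and of degree $b$ in the second variable. Each point of the image has at most $b$ preimages, and Theorem~\ref{thb} applies.
\end{proof}

\section{Coincidences on Curves and on Surfaces}
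\label{scoin}

\textit{From here to the end of Section~\ref{scubic} we assume that $d\ge2$.}

\bigskip

Given $(x,y)$ and orderings $u_1,\ldots,u_\nu$ and $v_1,\ldots,v_\nu$ of the roots of $H(x,U)$ and $H(y,U)$, put
$$
z_{ij}=\sum_{l=1}^\nu u_l^iv_l^j\qquad(0\le i,j<\nu).
$$
The tuples $(x,y,(z_{ij}))$ form an affine variety $W$, finite over the plane. Let $\Omega$ be the open subset of the plane where both polynomials have simple roots. On $\Omega$ the matrix $(z_{ij})$ depends only on the bijection $u_l\mapsto v_l$. It also determines this bijection, because Vandermonde matrices are invertible. So $W$ is a covering of $\Omega$ with $\nu!$ sheets.

Every coincidence lies in $\Omega$ and lifts to an integral point of $W$ with coordinates bounded by $N^{O(1)}$. Indeed, an isomorphism between the two fields gives a bijection for which each $z_{ij}$ is the trace of an algebraic integer.

\subsection{Curves}
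Call an irreducible plane curve $\Gamma$ meeting $\Omega$ \textit{split} if $H(x,U)$ and $H(y,U)$ have the same splitting field over $\bar\Q(\Gamma)$.

\begin{lemma}
\label{lsplit}
A line defined over $\Q$ and containing a coincidence is not split. If $|G|=3$, then no parabola is split.
\end{lemma}

\begin{proof}
On a horizontal or vertical line, one of the two polynomials is a product of linear factors and the other is irreducible. Suppose that the line $y=\alpha x+\beta$ is split, where $\alpha\in\Q^\times$ and $\beta\in\Q$. Comparing the branch points of the two splitting fields, we see that $\xi\mapsto\alpha\xi+\beta$ permutes $\CC$. Since $d\ge2$, this map has finite order. Hence the line is either $y=x$, or $x+y=\beta$ with $|\beta|\le2n_0$. Neither contains a coincidence.

A parabola has a parametrization $x=g(\tau)$, $y=h(\tau)$ by polynomials of degree $1$ or $2$, not both linear. If $|G|=3$, all non-trivial ramification indices of $t$ equal $3$. So the finite branch points of the two splitting fields over $\bar\Q(\tau)$ form the sets $g^{-1}(\CC)$ and $h^{-1}(\CC)$. Suppose that these sets are equal. If $\deg g\ne\deg h$, one of them has $d$ elements and the other at least $2d-1$, which is impossible. If $\deg g=\deg h=2$, the centroid of the set is the critical point of both $g$ and $h$. Then $h=\alpha g+\beta$, and the curve is a line.
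\end{proof}

\begin{proposition}
\label{pcurves}
A plane curve of degree at most $k$ contains $O\bigl((k^2+kN^{1/2})N^\eps\bigr)$ coincidences. If $|G|=3$, it contains $O\bigl((k^2+kN^{1/3})N^\eps\bigr)$ coincidences.
\end{proposition}

\begin{proof}
Put $b_0=3$ if $|G|=3$, and $b_0=2$ otherwise. By Theorem~\ref{tbcn}, the components of degree greater than $1/\eps$ contribute $O(k^2N^{2\eps})$ in total, and each remaining component of degree at least $b_0$ contributes $O(N^{1/b_0+\eps})$. We must prove the latter bound for a component $\Gamma$ of degree less than $b_0$. We may assume that $\Gamma$ contains at least five coincidences. It then has an equation with integral coefficients bounded by $N^{O(1)}$.

If $\Gamma$ is a conic with two points at infinity, completing squares leads to an equation $a\xi_1^2+b\xi_2^2=c$ with $abc\ne0$, in which all the integers involved are bounded by $N^{O(1)}$. Such an equation has $O(N^\eps)$ solutions \cite[Lemma~3.5]{VW95}.

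Otherwise $\Gamma$ is not split, by Lemma~\ref{lsplit}. The components of the preimage of $\Gamma\cap\Omega$ in $W$ are curves of bounded degree. They correspond to the orbits of the absolute Galois group of $\bar\Q(\Gamma)$ on the bijections between the two sets of roots, and the degree of a component over $\Gamma$ is the length of the orbit. An invariant bijection would make $\Gamma$ split, so all orbits have length at least $2$. If $|G|=3$, the Galois group acts through a $3$-group, and the lengths are at least $3$. It remains to apply Lemma~\ref{lcurve} to each component, with $h=x$ or $h=y$.
\end{proof}

\begin{corollary}
\label{csmall}
Fix $\gamma>0$. There are $O(N^{1/2+\nu^2\gamma+\eps})$ regular $n\le N$ with $m(n)<N^\gamma$.
\end{corollary}

\begin{proof}
For these $n$ the discriminant of $\Q(P_n)$ is $O(N^{\nu\gamma})$. By Schmidt~\cite{Sc95}, there are $O(Y^{(\nu+2)/4})$ fields of degree $\nu$ with discriminant at most $Y$ in absolute value. So only $O(N^{\nu^2\gamma})$ fields occur. If one of them first occurs at the regular integer $n_1$, its later occurrences give coincidences on the line $y=n_1$, and there are $O(N^{1/2+\eps})$ of those.
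\end{proof}

\subsection{Surfaces}
By a \textit{Laurent series} we mean the product of a power of $xy$ and a complex power series in $1/x$ and $1/y$ that converges for large $|x|$ and $|y|$.

\begin{lemma}
\label{lsurf}
There exist a plane curve $\Gamma_0$ and finitely many absolutely irreducible polynomials $\Phi\in\Z[x,y,Z]$, monic and of degree at least $|G|$ in $Z$, all independent of $N$, with the following property. For every coincidence $(x,y)\notin\Gamma_0$, one of the equations $\Phi(x,y,z)=0$ has a solution $z\in\Z$.

If $|G|=3$, these polynomials have degree $3$ in $Z$. If $\infty$ is not a critical value, then we may take $z=\psi(x,y)$, where $\psi$ belongs to a fixed finite set of Laurent series.
\end{lemma}

\begin{proof}
Treat $x$ and $y$ as independent variables. Choose integers $c_{ij}$ such that the $\nu!$ functions
$$
z_\pi=\sum_{i,j}c_{ij}\sum_lu_l^iv_{\pi(l)}^j\qquad(\pi\in S_\nu)
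$$
are distinct. The product $\prod_\pi(Z-z_\pi)$ belongs to $\Z[x,y,Z]$, and it has an integral root at each coincidence. Let $\Gamma_0$ be a curve containing the zeros of its discriminant.

The Galois group of $\bar\Q(x,y,u_1,\ldots,v_\nu)$ over $\bar\Q(x,y)$ is $G\times G$, and $1\times G$ permutes the $z_\pi$ freely. Hence every monic irreducible factor of the product over $\bar\Q$ has degree at least $|G|$. When $|G|=3$, this degree divides $9$ and is at most $6$, so it equals $3$. An integral zero of a factor not defined over $\Q$ is also a zero of a conjugate factor, and therefore lies above $\Gamma_0$. The factors defined over $\Q$ have integral coefficients by Gauss's lemma; these are our polynomials $\Phi$.

Finally, if $\infty$ is not critical, the roots of $H(x,U)$ are single-valued and holomorphic for $|x|>n_0$, and meromorphic at infinity. So each $z_\pi$ is a Laurent series, convergent for $|x|,|y|>n_0$.
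\end{proof}

\section{An Auxiliary Curve}
\label{saux}

In this section we fix an absolutely irreducible $\Phi\in\Z[x,y,Z]$, monic of degree $D\ge2$ in $Z$, and real numbers $\kappa>0$ and $0<\gamma\le1$. We set
\begin{equation}
\label{etheta}
\theta=\frac{\gamma^2}{8d^2},\qquad\delta=\frac\theta{20}.
\end{equation}
For use in condition~(iii) below, we also fix a Laurent series $\psi$ and a number $\rho\ge0$.

\begin{proposition}
\label{paux}
Let $q=N^s$ be a positive integer, and let $r=0$ or $\gamma\le r\le1/D$. Assume that
\begin{equation}
\label{econd}
1-\theta\le s+\kappa\sqrt D+\frac{rD}2\le\frac32.
\end{equation}
Let $\Sigma$ be a set of integral zeros $(x,y,z)$ of $\Phi$ with $n_0<y<x\le N$, having the following properties.
\begin{enumerate}
\item[\textup{(i)}] All the pairs $(x,y)$ are congruent modulo $q$ to one pair $(x_0,y_0)$.
\item[\textup{(ii)}] For each point of $\Sigma$, the numbers $F(x)$ and $F(y)$ have a common divisor $m'\ge N^\gamma$ coprime to $q$.
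\item[\textup{(iii)}] If $r>0$, then there is $\mu\in[N^{-\delta},1]$ such that all the points of $\Sigma$ satisfy
$$
y\ge N^{1-\delta},\qquad\mu\le y/x\le\mu(1+N^{-r}),\qquad z=(y/x)^\rho\psi(x,y).
$$
\end{enumerate}
Then the pairs $(x,y)$ lie on a plane curve of degree $O(N^\kappa)$.
\end{proposition}

The implied constant does not depend on $q$, $r$ or $\mu$. The proof occupies the rest of this section.

\subsection{The Determinant}
Let $R(x,y)\ne0$ be the $Z$-discriminant of $\Phi$. Adding the curve $R=0$ to the one we construct, we may assume that $R$ vanishes at no point of $\Sigma$. Put
$$
k=\lceil N^\kappa\rceil,\qquad\sigma=\frac\gamma{4d},\qquad\tau=\sqrt{1-\sigma^2}.
$$
Then $\sigma^2=\theta/2$, $\gamma\sigma/d=2\theta$ and $\tau\ge1-\sigma^2$. Consider the linearly independent polynomials
\begin{equation}
\label{ecols}
e_a(x)e_b(y)Z^c\qquad(\sigma k\le a+b\le k,\quad0\le c<D).
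\end{equation}
Their number is $M=(1+o(1))D\tau^2k^2/2$, and summation over all of them gives
\begin{equation}
\label{edegs}
\sum(a+b)\le(1+o(1))\frac{Dk^3}3\le\Bigl(\frac23+\sigma^2+o(1)\Bigr)kM.
\end{equation}

Take any $M$ points of $\Sigma$, and let $\Delta$ be the determinant of the values of the polynomials~\eqref{ecols} at these points, with rows indexed by the points. We shall prove that $\Delta=0$ when $N$ is large. It follows that some non-zero linear combination of the polynomials~\eqref{ecols} vanishes on $\Sigma$; this is also true, trivially, if $|\Sigma|<M$. The combination has degree less than $D$ in $Z$. So its resultant with $\Phi$ is a non-zero polynomial in $x$ and $y$ of degree $O(k)$, and this gives the required curve.

Suppose, then, that $\Delta\ne0$, and put $L=kM\log N$. Let $\omega_e(n)$ be the least possible value of $\sum(a+b)$ over $n$ distinct triples of non-negative integers $(a,b,c)$ with $c<e$. The $j$-th smallest value of $a+b$ is at least $\sqrt{2j/e}-2$. Therefore
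\begin{equation}
\label{eomega}
\omega_e(n)\ge\frac23n\sqrt{\frac{2n}e}-2n,\qquad\text{and in particular}\qquad\omega_D(M)\ge\Bigl(\frac{2\tau}3+o(1)\Bigr)kM.
\end{equation}

\subsection{The Lower Bound}
By~\eqref{ediv}, we may divide each row by $(m')^{\lceil\sigma k/d\rceil-2}$, where $m'$ is attached to this row by~(ii). The new matrix has integral entries, and its determinant $\Delta'$ satisfies
\begin{equation}
\label{egain}
\log|\Delta|\ge\log|\Delta'|+(2\theta+o(1))L.
\end{equation}

Each polynomial~\eqref{ecols} is an integral linear combination of the products $(x-x_0)^a(y-y_0)^bZ^c$ with $c<D$. Expand $\Delta$ by multilinearity in the columns. Only the terms with $M$ distinct triples $(a,b,c)$ survive, so $q^{\omega_D(M)}$ divides $\Delta$. The numbers $m'$ are coprime to $q$, so it also divides $\Delta'$. Thus the primes dividing $q$ contribute at least $(2\tau s/3+o(1))L$ to $\log|\Delta'|$.

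Now let $p\le k$. Call a row \textit{good} for $p$ if $p\nmid qm'R(x,y)$, and let $M_p$ be the number of good rows; thus $M_p=0$ if $p\mid q$. Sort the good rows by the residue of $(x,y,z)$ modulo $p$. By the Lang--Weil estimate, there are at most $p^2(1+O(p^{-1/2}))$ classes. Consider a class of $n$ rows, one of which is $(x_1,y_1,z_1)$. By Hensel's lemma, on this class $z$ is given by a power series in $x-x_1$ and $y-y_1$ with coefficients in $\Z_p$. Expanding as before, we find that every $n\times n$ minor formed from these rows is divisible by $p^{\omega_1(n)}$. This remains true after the division by powers of the $p$-adic units $m'$. Laplace's expansion, \eqref{eomega} and convexity now give
$$
\operatorname{ord}_p\Delta'\ge\frac{2\sqrt2}3\,\frac{M_p^{3/2}}p\bigl(1-O(p^{-1/2})\bigr)-2M.
$$
We have $M_p^{3/2}\ge M^{3/2}-\frac32M^{1/2}(M-M_p)$. For each row, $qm'R(x,y)$ is a non-zero integer bounded by $N^{O(1)}$, so the sum of $(\log p)/p$ over its prime divisors is $O(\log\log N)$. Hence
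$$
\sum_{p\le k}(M-M_p)\frac{\log p}p\ll M\log\log N.
$$
By the estimates of Chebyshev and Mertens, the primes $p\le k$ not dividing $q$ contribute to $\log|\Delta'|$ at least
$$
\frac{2\sqrt2}3M^{3/2}\bigl(\log k-O(\log\log N)\bigr)=\Bigl(\frac{2\tau}3\kappa\sqrt D+o(1)\Bigr)L.
$$
Since $s+\kappa\sqrt D\le3/2$, these two contributions and~\eqref{egain} yield
\begin{equation}
\label{elower}
\log|\Delta|\ge\Bigl(\frac23\bigl(s+\kappa\sqrt D\bigr)+2\theta-\sigma^2+o(1)\Bigr)L.
\end{equation}

\subsection{The Upper Bound}
We claim that
\begin{equation}
\label{eupper}
\log|\Delta|\le\Bigl(\frac23-\frac{rD}3+\sigma^2+4\delta+o(1)\Bigr)L.
\end{equation}
For $r=0$ this follows from~\eqref{edegs}, because the entries of the column $(a,b,c)$ are bounded by $e^{O(k)}N^{a+b+O(1)}$, and $\log M!=o(L)$.

Let $r>0$. Take a constant $c_0\ge1$ such that $\psi$ converges absolutely for $|x|,|y|\ge c_0/2$, and substitute
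$$
x=c_0N^\delta/v,\qquad y=\mu x(1+\xi),\qquad Z=\mu^\rho(1+\xi)^\rho\psi(x,y).
$$
The polynomial~\eqref{ecols} becomes a holomorphic function for $0<|v|\le1$ and $|\xi|\le1/2$. Along $v=0$ it has a pole of order at most $a+b+c_1$, with a constant integer $c_1$, and for $|v|=1$ it is bounded by $N^{(\delta+o(1))k}$. By Cauchy's inequalities it equals
\begin{equation}
\label{eseries}
\sum_{j\le a+b+c_1}\ \sum_{i\ge0}c_{ji}v^{-j}(2\xi)^i,\qquad|c_{ji}|\le N^{(\delta+o(1))k}.
\end{equation}
Put $K=k+c_1$ and $N_1=N^{1-3\delta}$. At the points of $\Sigma$ we have $N_1\le1/v\le N$ and $0\le2\xi\le N_1^{-r}$. In particular $v^{-j}\le N^KN_1^{j-K}$ for $j\le K$. So the term $(j,i)$ of~\eqref{eseries} is bounded by $N^{(4\delta+o(1))k}N_1^{j-ri}$.

Expand $\Delta$ by choosing one term $(j,i)$ in each column. A choice contributes zero unless its $M$ pairs $(j,i)$ are distinct. For a choice with distinct pairs,
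$$
\sum j\le\Bigl(\frac23+\sigma^2+o(1)\Bigr)kM,\qquad\sum\Bigl(j-\frac iD\Bigr)\le KM-\omega_D(M)\le\Bigl(\frac13+\sigma^2+o(1)\Bigr)kM.
$$
The first inequality comes from~\eqref{edegs}. The second holds because the triples $(K-j,\lfloor i/D\rfloor,i\bmod D)$ are distinct. Adding the two with the non-negative weights $1-rD$ and $rD$, we obtain
$$
\sum(j-ri)\le E_0,\qquad\text{where}\quad E_0=\Bigl(\frac23-\frac{rD}3+\sigma^2+o(1)\Bigr)kM.
$$
Hence $N_1^{\sum(j-ri)}\le N^{E_0}2^{\sum(j-ri)}$. Summing over all choices, we find
$$
|\Delta|\le M!\,N^{(4\delta+o(1))kM+E_0}\Bigl(\frac{2^{K+1}}{1-2^{-r}}\Bigr)^M,
$$
which proves~\eqref{eupper}.

\subsection{Completing the Proof}
By~\eqref{econd}, the coefficient of $L$ in~\eqref{elower} exceeds that in~\eqref{eupper} by at least
$$
-\frac23\theta+2\theta-2\sigma^2-4\delta+o(1)=\frac2{15}\theta+o(1).
$$
For large $N$ this is a contradiction, and Proposition~\ref{paux} is proved.\qed

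\section{Double Covers Unramified at Infinity}
\label{seven}

In this section and the next $\nu=2$. We take $H=U^2-f(T)$, where $f$ is a non-zero integral multiple of $F$, with leading coefficient $f_0$. Then $\infty$ is critical if and only if $d$ is odd. For regular $n$, the number $m(n)$ is the product of the primes $p>p_0$ dividing $f(n)$ to an odd power. At every coincidence the number
\begin{equation}
\label{ez}
z=\sqrt{f(x)f(y)}=|f_0|(xy)^{d/2}\varphi(1/x)\varphi(1/y)
\end{equation}
is a positive integer. Here $\varphi\in1+T\Q[[T]]$ is a convergent power series.

When $d$ is even, \eqref{ez} is a Laurent series with rational coefficients, and we can use Runge's method.

\begin{proposition}
\label{prunge}
Assume that $d$ is even, and fix $0<\gamma\le1$. Then the coincidences of modulus at least $N^\gamma$ lie on a plane curve of degree $O(1)$.
\end{proposition}

\begin{proof}
In this proof put $\sigma=\gamma/(2d)$. The modulus divides $F(y)\ne0$, so $x>y\ge N^\sigma$ for large $N$. Fix an integer $J\ge12/\sigma^3$. There are $\alpha,\beta\in[\sigma,1]\cap J^{-1}\Z$ such that
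$$
N^{\alpha-1/J}<x\le N^\alpha,\qquad N^{\beta-1/J}<y\le N^\beta.
$$
It suffices to treat each of the finitely many pairs $(\alpha,\beta)$ separately.

Let $k$ be a large integer independent of $N$. Consider the functions $h=A+zB$, where $A$ and $B$ are rational linear combinations of the products
$$
e_a(x)e_b(y)\qquad(0\le a\le k/\alpha,\quad0\le b\le k/\beta,\quad a+b\ge\sigma k).
$$
The number of coefficients at our disposal is
$$
\frac{2k^2}{\alpha\beta}-\sigma^2k^2+O(k).
$$
By~\eqref{ez}, $h$ is a series with rational coefficients in the monomials $x^ay^b$, where $a$ and $b$ are integers, possibly negative, with $a\le a_1=\lfloor k/\alpha\rfloor+d$ and $b\le b_1=\lfloor k/\beta\rfloor+d$. The number of these monomials with $\alpha a+\beta b\ge\sigma^2k$ is
$$
\frac{(2-\sigma^2)^2k^2}{2\alpha\beta}+O(k)\le\frac{2k^2}{\alpha\beta}-\frac32\sigma^2k^2+O(k).
$$
So we can fix $k>4/\sigma^2$ and a pair $(A,B)\ne(0,0)$ for which none of them occurs in $h$. Clearing denominators, we make $A$ and $B$ integral combinations of the products $e_a(x)e_b(y)$.

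Put $w=\alpha a_1+\beta b_1$, so that $w\le2k+2d\le3k$. We have
$$
h=x^{a_1}y^{b_1}\sum_{\alpha i+\beta j>w-\sigma^2k}c_{ij}x^{-i}y^{-j},
$$
where $i,j\ge0$ and $c_{ij}\ll c_0^{i+j}$ for some constant $c_0$. For large $N$, both $x\ge2c_0N^{\alpha(1-2/(\sigma J))}$ and $y\ge2c_0N^{\beta(1-2/(\sigma J))}$. Therefore
$$
h(x,y)\ll N^{w-(1-2/(\sigma J))(w-\sigma^2k)}\le N^{\sigma^2k+6k/(\sigma J)}\le N^{3\sigma^2k/2}.
$$
On the other hand, $h(x,y)$ is an integer, and by~\eqref{ediv} it is divisible by an integer of size at least $N^{\gamma(\sigma k/d-2)}\ge N^{2\sigma^2k-2}$. As $\sigma^2k>4$, it vanishes for large $N$. Thus $(x,y)$ is a zero of $A^2-f(x)f(y)B^2$. This polynomial is non-zero, because $f(x)f(y)$ is not a square in $\Q(x,y)$.
\end{proof}

\section{Double Covers Ramified at Infinity}
\label{sodd}

\textit{We keep $f$, $f_0$ and $z$ as in Section~\ref{seven}, and assume that $d\ge3$ is odd.}

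\bigskip

Runge's method no longer applies. We use instead a divisor of the modulus, which confines both $x$ and $y$ to a few residue classes at once. Fix $0<\gamma\le1/6$ and define $\theta$ by~\eqref{etheta}. Call a regular $n\le N$ \textit{convenient} if $m(n)$ has a divisor in the interval $[N^{1/2},N^{1-2\gamma}]$.

\begin{proposition}
\label{podd}
We have $\DD(N)\ge\bigl|\{n\le N:\text{$n$ is convenient}\}\bigr|-o(N)$.
\end{proposition}

\subsection{Cells}
We begin by sharpening Corollary~\ref{csmall}.

\begin{lemma}
\label{lsmall}
There are $O(N^{1-\gamma/2+\eps})$ regular $n\le N$ with $m(n)<N^{1-\gamma}$.
\end{lemma}

\begin{proof}
If $m(n)=m$, then $n$ gives an integral point on the curve $cmZ^2=f(x)$, where $c$ belongs to a fixed finite set. Also, $n$ is congruent to one of the $O(N^\eps)$ roots $x_0\in[0,m)$ of $F$ modulo $m$. Lemma~\ref{lcurve} with $h=(x-x_0)/m$ and $b=2$ leaves $O((N/m)^{1/2}N^\eps)$ values of $n$. Now sum over $m$.
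\end{proof}

In view of this lemma and~\eqref{ebasic}, it suffices to show that there are $o(N)$ coincidences such that $y\ge N/\log N$ and the modulus is at least $N^{1-\gamma}$ and has a divisor in $[N^{1/2},N^{1-2\gamma}]$. We distribute these coincidences among \textit{cells}. A cell is specified by the following data.
\begin{itemize}
\item A square-free $q=N^s$ with $1/2\le s\le1-2\gamma$. We require that $q$ divide the modulus, and we put
$$
r=1-s-\theta,\qquad\text{so that}\quad\gamma\le r\le1/2.
$$
\item Two roots $x_0,y_0$ of $F$ modulo $q$; there are $O(N^\eps)$ choices. We require $(x,y)\equiv(x_0,y_0)\bmod q$.
\item A number $\mu=(1+N^{-r})^{-i}\ge1/(2\log N)$, where $i$ is a positive integer. We require that $\mu\le y/x\le\mu(1+N^{-r})$.
\end{itemize}

Apply Proposition~\ref{paux} with $\Phi=Z^2-f(x)f(y)$, $\rho=1/2$ and $\kappa=\theta/10$, taking for $m'$ the modulus divided by $q$. We find that
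\begin{equation}
\label{ecell}
\text{each cell lies on a plane curve of degree $O(N^{\theta/10})$.}
\end{equation}
There are about $N^{1-\theta}$ cells, so Proposition~\ref{pcurves} is much too weak for counting points on these curves. We shall construct functions that take small integral values on a cell, and use them in Lemma~\ref{lcurve}.

\subsection{Small Functions on a Cell}
Put $\lambda=\sqrt{y/x}$ and $\lambda_0=\sqrt\mu$. On the cell we have $0\le\lambda-\lambda_0\le N^{-r}$. For a real polynomial $P=\sum_ip_i(\lambda-\lambda_0)^i$ set
$$
\|P\|=\sum_i|p_i|N^{-ri}.
$$
This norm is submultiplicative, and it bounds $|P(\lambda)|$ on the cell. Let $S=S(\lambda_0)$ be the least number $S\ge1$ such that $\|a+b\lambda\|\ge N^{-r/2}/S$ for all non-zero $(a,b)\in\Z^2$. Clearly $S\le N^{r/2}$. The set $\|a+b\lambda\|\le1$ has area $2N^r$. So Minkowski's second theorem provides linearly independent $\ell_1,\ell_2\in\Z+\Z\lambda$ with
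\begin{equation}
\label{emink}
\|\ell_1\|,\|\ell_2\|\le2SN^{-r/2}.
\end{equation}

\begin{lemma}
\label{lskew}
For each $q$, the sum of $S(\lambda_0)$ over all possible $\lambda_0$ is $O(N^{r+\eps})$.
\end{lemma}

\begin{proof}
The numbers $\lambda_0$ lie in $(0,1]$, and their mutual distances are at least $N^{-r-o(1)}$. Let $S_0\ge2$. If $S(\lambda_0)\ge S_0$, then there are integers $a$ and $b$ with
$$
1\le b\le N^{r/2}/S_0,\qquad|a+b\lambda_0|\le N^{-r/2}/S_0.
$$
For each $b$ there are $O(b)$ possible $a$. Given $a$ and $b$, the number $\lambda_0$ lies in an interval of length $2N^{-r/2}/(S_0b)\ge2N^{-r}$, which leaves at most $N^{r/2+o(1)}/(S_0b)$ values. Hence $S(\lambda_0)\ge S_0$ for at most $N^{r+o(1)}/S_0^2$ values of $\lambda_0$. Dyadic summation completes the proof.
\end{proof}

For $j\ge0$ let $V_j$ be the space of polynomials $A+ZB$, where $A,B\in\R[x,y]$ satisfy $\deg A\le j$ and $\deg B\le j-d$. Put $V_{-1}=0$. Given a cell, write $|h|$ for the maximum of $|h(x,y,z)|$ over its points. Fix an integer $k$, and let $\Lambda\subset V_k$ be the group of those $A+ZB$ for which $A$ and $B$ are polynomials in $(x-x_0)/q$ and $(y-y_0)/q$ with integral coefficients. The elements of $\Lambda$ take integral values on the cell.

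\begin{lemma}
\label{lgen}
For large $N$, the group $\Lambda$ is generated by elements $h$ with $|h|\le(N^\theta S^2)^kN^{4d}$.
\end{lemma}

\begin{proof}
Let $j\le k$. Substitute $y=\lambda^2x$, and replace $Z$ by the series~\eqref{ez}. An element $h\in V_j$ becomes a series $\sum_{i\le j}x^ih_i(\lambda)$, in which the $h_i$ are Laurent polynomials. We call $h_j$ the \textit{leading coefficient} of $h\in V_j$. Since $d$ is odd, it vanishes exactly when $h\in V_{j-1}$.

The leading coefficients fill the space $\LL_j$ spanned by the powers $\lambda^e$ with $e$ even and $0\le e\le2j$, or with $e$ odd and $d\le e\le2j-d$. In particular, $\LL_j$ contains $\lambda^dQ$ for every polynomial $Q$ of degree at most $2j-2d$. Looking at monomials in $(x-x_0)/q$ and $(y-y_0)/q$, we also see that the leading coefficients of the elements of $\Lambda\cap V_j$ include
$$
c_j(\LL_j\cap\Z[\lambda]),\qquad\text{where}\quad c_j=|f_0|q^{d-j}.
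$$

\textbf{Lifting.} \textit{Every $P\in\LL_j$ is the leading coefficient of some $h\in V_j$ with $|h|\le N^{j+d+o(1)}\|P\|$.}

Let $C_P$ be the largest absolute value of a coefficient of $P$. Since $\deg P\le2j$, we have $C_P\ll N^{2rj}\|P\|$. Start from an $h\in V_j$ with leading coefficient $P$ and with coefficients $O(C_P)$. For $i=j-1,j-2,\ldots,d$ in turn, let $Q$ be the Taylor polynomial of degree $2i-2d$ of $\lambda^{-d}h_i$ at $\lambda_0$. Subtract from $h$ an element of $V_i$ with leading coefficient $\lambda^dQ$ and with coefficients of the same order as those of $Q$. There are $O(1)$ steps and $1/\lambda_0=N^{o(1)}$, so the coefficients of $h$ remain bounded by $C_PN^{o(1)}$.

At the end, for $d\le i<j$, the function $h_i$ vanishes at $\lambda_0$ to order greater than $2i-2d$. Hence on the cell
$$
|x^ih_i(\lambda)|\le C_PN^{i-2r(i-d)+o(1)}\le C_PN^{(1-2r)j+d+o(1)}.
$$
This is where we use $r\le1/2$. The terms with $i<\min\{d,j\}$ are dominated by a geometric series with sum at most $C_PN^{d+o(1)}$. The leading term is at most $N^j\|P\|$. Adding these bounds proves the assertion.

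\textbf{Rounding.} \textit{Every $P\in\LL_j$ is a sum $P'+P''$ with $P'\in\LL_j\cap\Z[\lambda]$ and $\|P''\|\le(S^2N^{-r})^jN^{d+o(1)}$.}

We may assume that the coefficients of $P$ lie in $[0,1)$. For $j<d$ take $P'=0$. For $j\ge d$ let $Q$ be the Taylor polynomial of degree $2j-2d$ of $\lambda^{-d}P$ at $\lambda_0$. Then
$$
\|P-\lambda^dQ\|\le N^{-2r(j-d)+o(1)}.
$$
Write $Q$ in the basis $\ell_1^i\ell_2^{2j-2d-i}$ and round its coordinates to integers. By~\eqref{emink}, the resulting $Q'\in\Z[\lambda]$ satisfies $\|Q-Q'\|\ll(S^2N^{-r})^{j-d}$. So $P'=\lambda^dQ'$ has the required property.

\textbf{Conclusion.} Let $h\in V_j$, and write its leading coefficient as $c_j(P'+P'')$. Subtract from $h$ an element of $\Lambda\cap V_j$ with leading coefficient $c_jP'$, and also the lift of $c_jP''$ constructed above. What remains belongs to $V_{j-1}$. Since $N^{1-r}/q=N^\theta$, the lift is bounded on the cell by $(N^\theta S^2)^jN^{3d+o(1)}$. Descending from $j=k$ to $j=0$, we see that every element of $V_k$ lies within
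$$
\varrho=\tfrac13(N^\theta S^2)^kN^{4d}
$$
of $\Lambda$, in the seminorm $|\cdot|$.

Now let $h\in\Lambda$, and take a positive integer $n\ge|h|/\varrho$. For $0\le i\le n$ choose $g_i\in\Lambda$ within $\varrho$ of $ih/n$, with $g_0=0$ and $g_n=h$. Then $h$ is the sum of the differences $g_i-g_{i-1}$, and $|g_i-g_{i-1}|\le3\varrho$.
\end{proof}

\begin{lemma}
\label{lcell}
Fix $C\ge1$. An irreducible plane curve $\Gamma$ of degree at most $C$ contains $O(SN^{\theta/2+\eps})$ points of a given cell.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ contains two coincidences. Let $\tilde\Gamma$ be one of the at most two components of its preimage in the surface $Z^2=f(x)f(y)$. For a place $v$ of $\bar\Q(\tilde\Gamma)$ put $n_v=\max\{0,-v(x),-v(y)\}$. The sum of the $n_v$ is the product of $\deg\Gamma$ and the degree of $\tilde\Gamma$ over $\Gamma$. If $\Gamma$ is a line, the second factor is $2$, by Lemma~\ref{lsplit}. So $\sum n_v\ge2$ in all cases.

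The group $\Lambda$ contains $x^k$ and $y^k$. Hence for each of the $O(1)$ places with $n_v>0$, one of the generators from Lemma~\ref{lgen} has a pole of order at least $kn_v$ at $v$. Some linear combination $h$ of these $O(1)$ generators, with bounded integral coefficients, has this property at all these places simultaneously: we only have to avoid $O(1)$ proper linear subspaces. The function $h$ has degree at least $2k$ on $\tilde\Gamma$. By Lemma~\ref{lcurve}, the number of points in question is
$$
\ll\bigl((N^\theta S^2)^kN^{4d}\bigr)^{1/(2k)}N^\eps=SN^{\theta/2+2d/k+\eps}.
$$
It remains to choose $k\ge2d/\eps$.
\end{proof}

\subsection{Proof of Proposition~\ref{podd}}
Consider the curve~\eqref{ecell}. Apply Theorem~\ref{tbcn} to its components of degree greater than $1/\eps$, and Lemma~\ref{lcell} to the others. The number of points in the cell is
$$
\ll N^{\theta/5+\eps}+SN^{\theta/10+\theta/2+\eps}\ll SN^{3\theta/5+\eps}.
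$$
Sum over $\lambda_0$ by Lemma~\ref{lskew}, recalling that $N^r=N^{1-\theta}/q$, and then over $x_0$, $y_0$ and $q$. All the cells together contain
$$
\ll N^{1-2\theta/5+\eps}\sum_{q\le N}\frac1q=o(N)
$$
coincidences, as required.\qed

\section{Pure Cubic Covers}
\label{scubic}

\textit{In this section $|G|=3$ and $\infty$ is a critical value.}

\bigskip

Now $\nu=3$, and $t$ has a single pole. The completion of $\Q(X)$ at this pole is obtained from $\Q((1/t))$ by adjoining a cube root of a rational multiple of $t$. So the discriminant of $H$ is $-3$ times a square in $\Q((1/t))$. It is also a constant times a square in $\Q(t)$, because $G$ is the alternating group. Hence it is $-3$ times a square in $\Q(t)$, and by Cardano's formula $\Q(X)/\Q(t)$ is a pure cubic extension. We may therefore take
$$
H=U^3-f(T),\qquad f=cf_1f_2^2,
$$
where $c\in\Z$, $f_1,f_2\in\Z[T]$, and $f_1f_2$ is separable. Put $d_i=\deg f_i$. Since $\infty$ is critical, $3$ does not divide $d_1+2d_2$. In particular $d_1\ne d_2$.

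By Kummer theory, at every coincidence one of the numbers $f(x)f(y)^2$ and $f(x)f(y)$ is a cube. We show that the second possibility can be ignored.

\begin{lemma}
\label{lcubic}
There is a set $E_1$ with $|E_1|\ll N/\log\log N$ such that $f(x)f(y)^2$ is a cube for every coincidence with $x,y\notin E_1$.
\end{lemma}

\begin{proof}
Let $\PP$ be the set of primes in $[\log N,N^{1/4}]$ modulo which $f_1f_2$ has $d$ distinct roots. By Chebotarev's theorem, the sum $Y=\sum_{p\in\PP}1/p$ satisfies $Y\gg\log\log N$. Let $w_i(n)$ be the number of primes $p\in\PP$ dividing $f_i(n)$. Expanding the square, as in Tur\'an's classical argument, we obtain
$$
\sum_{n\le N}\bigl(w_i(n)-d_iY\bigr)^2\ll NY\qquad(i=1,2).
$$
Let $E_1$ consist of the $n\le N$ such that $|w_i(n)-d_iY|\ge Y/2$ for some $i$, or $p^2\mid f_1(n)f_2(n)$ for some $p\in\PP$. Then $|E_1|\ll N/Y+N/\log N$.

Suppose that $x,y\notin E_1$ and that $f(x)f(y)$ is a cube. For $p\in\PP$ and large $N$,
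$$
p\mid f_1(x)\iff\operatorname{ord}_pf(x)=1\iff\operatorname{ord}_pf(y)=2\iff p\mid f_2(y).
$$
Thus $w_1(x)=w_2(y)$. This gives $|d_1-d_2|Y<Y$, a contradiction.
\end{proof}

The coincidences with $x,y\notin E_1$ therefore lift to integral zeros of the absolutely irreducible polynomial $\Phi=Z^3-f(x)f(y)^2$. With $e=\deg f$, the real cube root $z$ is the product of $x^{e/3}y^{2e/3}=(y/x)^{2e/3}x^e$ and a convergent power series in $1/x$ and $1/y$. So $z$ has the shape required in condition~(iii) of Proposition~\ref{paux}, with $\rho=2e/3$.

\section{Proof of Theorems~\ref{tmain} and~\ref{tall}}
\label{sproofs}

Denote by $E(\gamma)$ the set of regular $n\le N$ with $m(n)<N^\gamma$. Its size is bounded by Corollary~\ref{csmall}. Once $\gamma$ is chosen, $\theta$ and $\delta$ are given by~\eqref{etheta}.

\subsection{Proof of Theorem~\ref{tmain}}

\subsubsection*{The case $|G|\ge4$}
Take $\gamma=1/(2\nu^2\sqrt{|G|})$, so that $|E(\gamma)|\ll N^{1/2+1/(2\sqrt{|G|})+\eps}$. Apply Proposition~\ref{paux} to each polynomial $\Phi$ of Lemma~\ref{lsurf}, with $q=1$, $r=0$ and $\kappa=(1-\theta)/\sqrt D$, taking for $m'$ the modulus. We find that the coincidences with $x,y\notin E(\gamma)$ lie on a curve of degree $O(N^{(1-\theta)/\sqrt{|G|}})$. This exponent is less than $1/2$. So Proposition~\ref{pcurves} and~\eqref{ebasic} give
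$$
N-\DD(N)\ll N^{1/2+(1-\theta)/\sqrt{|G|}+\eps}.
$$
Since $d$ and $|G|$ are bounded in terms of $\bfg$ and $\nu$, this proves~(a).

\subsubsection*{The case $|G|=3$}
Take $\gamma=1/36$. Let $E$ consist of $E(\gamma)$ and of the integers $n<N^{1-\delta}$; if $\infty$ is critical, add the set $E_1$ from Lemma~\ref{lcubic}. Then $|E|\ll N^{1-\delta}$ in case~(b), and $|E|\ll N/\log\log N$ in case~(c).

Consider the coincidences with $x,y\notin E$. In case~(b) we discard the $O(N^{1/3+\eps})$ of them lying on $\Gamma_0$ and use Lemma~\ref{lsurf}. In case~(c) we use Section~\ref{scubic}. Either way, they lift to integral points on $O(1)$ surfaces with $D=3$, and $z$ is given by one of $O(1)$ expressions $(y/x)^\rho\psi(x,y)$.

Cover $[N^{-\delta},1]$ by $O(N^{1/3}\log N)$ intervals $[\mu,\mu(1+N^{-1/3})]$ with $\mu\in[N^{-\delta},1]$. For each interval apply Proposition~\ref{paux} with $q=1$, $r=1/3$ and $\kappa=1/(2\sqrt3)$. By Proposition~\ref{pcurves}, the total number of coincidences under consideration is
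$$
\ll N^{1/3+\eps}\bigl(N^{2\kappa}+N^{\kappa+1/3}\bigr)\ll N^{0.96}.
$$
Together with~\eqref{ebasic}, this proves~(b) and~(c).

\subsubsection*{The case $|G|=2$}
If $d$ is even, then Propositions~\ref{prunge} and~\ref{pcurves}, combined with~\eqref{ebasic} for $E=E(\gamma)$, give $N-\DD(N)\ll N^{1/2+4\gamma+\eps}$. Since $\gamma$ is arbitrarily small, this proves~(d).

Now let $d$ be odd, and let $f$ have a rational root $a/b$, with $b>0$ and $\gcd(a,b)=1$. Fix $0<\gamma<1/10$. Choose $p_1\ge p_0$ so large that no prime $p>p_1$ divides both $bn-a$ and $f(n)/(bn-a)$. Let $w(n)$ be the product of the primes $p>p_1$ dividing $bn-a$ exactly once. Then $w(n)\mid m(n)$ for regular $n$. The quotient $(bn-a)/w(n)$ is at most a constant times the powerful part of $bn-a$. Hence $w(n)\ge N/\log N$ for all but $o(N)$ of the integers $n\le N$.

By Brun's sieve, $bn-a$ has a prime divisor $p\in[N^{3\gamma},N^{1/3}]$ for all but $O(\gamma N)$ of the integers $n\le N$, where the implied constant does not depend on $\gamma$. With $o(N)$ further exceptions, $p$ divides $w(n)$, and then $w(n)/p$ is a divisor of $m(n)$ in $[N^{1/2},N^{1-2\gamma}]$. Proposition~\ref{podd} now gives $N-\DD(N)\le O(\gamma N)+o(N)$. Since $\gamma$ is arbitrarily small, $\DD(N)\sim N$.\qed

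\subsection{Proof of Theorem~\ref{tall}}
After Theorem~\ref{tmain}, two cases remain.

\subsubsection*{The case $\nu=2$ with odd $d\ge3$}
Take $\gamma=1/6$ in Section~\ref{sodd}. Let $F_1\in\Z[T]$ be an irreducible factor of $F$, and let $w(n)$ now denote the number of primes $p\in(N^{1/4},N^{1/3}]$ dividing $F_1(n)$. For all but $O(N^{3/4})$ of the integers $n\le N$, the number $n$ is regular and each of these primes divides $f(n)$ exactly once. If such an $n$ has $w(n)\ge2$, then $m(n)$ has a divisor in $[N^{1/2},N^{2/3}]$, and $n$ is convenient.

Let $\rho_1(p)$ be the number of roots of $F_1$ modulo $p$. By the Prime Ideal Theorem, the sum of $\rho_1(p)/p$ over our range of primes tends to $\ell=\log(4/3)$. There are only $o(N)$ products of at most three of these primes. Hence
$$
\sum_{n\le N}\binom{w(n)}j=\Bigl(\frac{\ell^j}{j!}+o(1)\Bigr)N\qquad(j=2,3).
$$
The quantity $\binom w2-2\binom w3$ vanishes for $w=0,1$, and is at most $1$ for every integer $w\ge2$. So Proposition~\ref{podd} yields
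$$
\liminf_{N\to\infty}\frac{\DD(N)}N\ge\frac{\ell^2}2-\frac{\ell^3}3=0.03344\ldots>\frac1{30}.
$$

\subsubsection*{The case $d=1$}
Here the bound $\DD(N)\gg N$ is contained in~\cite{BL17b}, and we only need an absolute constant. The finite critical value is a rational number $a/b$, with $b>0$ and $\gcd(a,b)=1$. By the Riemann--Hurwitz formula, $\bfg=0$ and $t$ is totally ramified over $a/b$ and over $\infty$. The two ramification points are rational, so $\Q(X)=\Q(u)$ with $u^\nu=c(bt-a)$ for some non-zero integer $c$.

The number $w=bn-a$ is positive and square-free for at least $(6/\pi^2+o(1))N$ integers $n\le N$. With finitely many exceptions, such a $w$ has a prime divisor $p\nmid c\nu$. Suppose that two of these values $w$ and $w'$ give isomorphic fields, and let $K$ be the field of $\nu$-th roots of unity. By Kummer theory, $cw$ and $cw'$ generate the same subgroup of $K^\times/(K^\times)^\nu$. This subgroup has order $\nu$, because $p$ is unramified in $K$. Thus $cw'=(cw)^j\xi^\nu$, with $\xi\in K$ and $\gcd(j,\nu)=1$. Comparing valuations above $p$, we find that $j\equiv1\bmod\nu$. So $U^\nu-w'/w$ has a root in $K$.

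If $w\ne w'$, some prime occurs in $w'/w$ with exponent $\pm1$, and this polynomial is irreducible over $\Q$. That is impossible, since $[K:\Q]<\nu$. Therefore $\DD(N)\ge(6/\pi^2+o(1))N$.\qed

{\small
\begin{thebibliography}{99}

\bibitem{Bi18}
Yu.~Bilu, Counting number fields in fibers (with an appendix by J.~Gillibert), \textit{Math. Z.} \textbf{288} (2018), 541--563.

\bibitem{BL17}
Yu.~Bilu, F.~Luca, Diversity in parametric families of number fields, in \textit{Number Theory -- Diophantine Problems, Uniform Distribution and Applications}, Springer, 2017, 169--191; arXiv:1607.00904.

\bibitem{BL17b}
Yu.~Bilu, F.~Luca, Number fields in fibers: the geometrically abelian case with rational critical values, \textit{Period. Math. Hungar.} \textbf{75} (2017), 315--321.

\bibitem{BCN24}
G.~Binyamini, R.~Cluckers, D.~Novikov, Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth, \textit{Int. Math. Res. Not.} (2024); arXiv:2302.04209.

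\bibitem{BP89}
E.~Bombieri, J.~Pila, The number of integral points on arcs and ovals, \textit{Duke Math. J.} \textbf{59} (1989), 337--357.

\bibitem{BWX26}
R.~de la Bret\`eche, V.~Y.~Wang, M.~W.~Xu, Random multiplicative functions and making squares from polynomial values, arXiv:2607.06398.

\bibitem{BH05}
T.~D.~Browning, D.~R.~Heath-Brown, Plane curves in boxes and equal sums of two powers, \textit{Math. Z.} \textbf{251} (2005), 233--247.

\bibitem{BCSSV25}
T.~Buggenhout, R.~Cluckers, P.~Salberger, T.~Santens, F.~Vermeulen, Serre's question on thin sets in projective space, arXiv:2506.13471.

\bibitem{CZ03}
P.~Corvaja, U.~Zannier, On the number of integral points on algebraic curves, \textit{J. reine angew. Math.} \textbf{565} (2003), 27--42.

\bibitem{CGT03}
P.~Cutter, A.~Granville, T.~J.~Tucker, The number of fields generated by the square root of a given polynomial, \textit{Canad. Math. Bull.} \textbf{46} (2003), 71--79.

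\bibitem{De17}
P.~D\`ebes, On the Malle conjecture and the self-twisted cover, \textit{Israel J. Math.} \textbf{218} (2017), 101--131.

\bibitem{DZ94}
R.~Dvornicich, U.~Zannier, Fields containing values of algebraic functions, \textit{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) \textbf{21} (1994), 421--443.

\bibitem{DZ95}
R.~Dvornicich, U.~Zannier, Fields containing values of algebraic functions II (On a conjecture of Schinzel), \textit{Acta Arith.} \textbf{72} (1995), 201--210.

\bibitem{HO17}
H.~Hasson, A.~Obus, The $abc$ conjecture implies the weak diversity conjecture, arXiv:1706.05782.

\bibitem{HB06}
D.~R.~Heath-Brown, Counting rational points on algebraic varieties, in \textit{Analytic Number Theory}, Lecture Notes in Math. \textbf{1891}, Springer, 2006, 51--95.

\bibitem{HB09}
D.~R.~Heath-Brown, Sums and differences of three $k$th powers, \textit{J. Number Theory} \textbf{129} (2009), 1579--1594.

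\bibitem{Ho67}
C.~Hooley, On the power free values of polynomials, \textit{Mathematika} \textbf{14} (1967), 21--26.

\bibitem{OA26}
OpenAI, Squarefree values of quartics and power-free values of polynomials, preprint, 2026, \url{github.com/openai/math}.

\bibitem{Sa23}
P.~Salberger, Counting rational points on projective varieties, \textit{Proc. London Math. Soc.} \textbf{126} (2023), 1092--1133.

\bibitem{Sc95}
W.~M.~Schmidt, Number fields of given degree and bounded discriminant, \textit{Ast\'erisque} \textbf{228} (1995), 189--195.

\bibitem{Se97}
J.-P.~Serre, \textit{Lectures on the Mordell--Weil Theorem}, 3rd edition, Vieweg, 1997.

\bibitem{Si05}
J.~H.~Silverman, Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups, \textit{Monatsh. Math.} \textbf{145} (2005), 333--350.

\bibitem{VW95}
R.~C.~Vaughan, T.~D.~Wooley, Further improvements in Waring's problem, \textit{Acta Math.} \textbf{174} (1995), 147--240.

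\end{thebibliography}
}

\end{document}
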